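\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{te}{Theorem}[section]
\newtheorem{coro}[te]{Corollary}
\newtheorem{lem}[te]{Lemma}
\numberwithin{equation}{section}
\def\a{{\boldsymbol a}}\def\b{{\boldsymbol b}}\def\m{{\boldsymbol m}}
\def\t{{\boldsymbol t}}\def\u{{\boldsymbol u}}\def\v{{\boldsymbol v}}
\def\x{{\boldsymbol x}}\def\y{{\boldsymbol y}}
\def\F{{\boldsymbol F}}\def\G{{\boldsymbol G}}
\def\bxi{{\boldsymbol\xi}}\def\bpi{{\boldsymbol\pi}}\def\bth{{\boldsymbol\theta}}
\def\C{{\mathbb C}}\def\R{{\mathbb R}}\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}\def\N{{\mathbb N}}\def\P{{\mathbb P}}
\def\eps{\varepsilon}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\Disc}{Disc}

\begin{document}
\title{The Hasse principle for random members of a linear system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11E76, 11D45, 14G12}
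\keywords{Hasse principle, linear systems, thin sets, determinant method}

\begin{abstract}
Let $F_1,\ldots,F_N$ be any integral forms of degree $d$ in $n$ variables with no common non-trivial complex zero. We prove that whenever $n\ge d+2\log n+12$, almost all of the equations $a_1F_1+\cdots+a_NF_N=0$ satisfy the Hasse principle, and we determine the typical size of the smallest solution. The number of variables is within $O(\log d)$ of the Fano range $n>d$, and the number of random coefficients may be as small as $n$. The same conclusion holds when the coefficients are confined to a non-singular hypersurface of large dimension, where Flores Galiote and Yeon required $n>24d$ for the family of all forms. The main ingredient is a nearly optimal bound for the number of rational points whose image under a morphism lies in a linear space of small height.
\end{abstract}
\maketitle

\section{Introduction and statement of the results}

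The subject of this paper is the solubility of a random member of a linear system of hypersurfaces. We first fix the setting. Let $d\ge2$, and let $\F=(F_1,\ldots,F_N)$ be a vector of integral forms of degree $d$ in $n$ variables. We assume throughout that $\F$ is \emph{base-point-free}, which means that $\F(\x)\neq\boldsymbol 0$ for all non-zero $\x\in\C^n$. For $\a\in\Z^N$, put $f_{\a}(\x)=\langle\a,\F(\x)\rangle$.

When $\F$ consists of all monomials of degree $d$, Poonen and Voloch \cite{PV} conjectured that almost all of the equations $f_{\a}(\x)=0$ satisfy the Hasse principle in the Fano range $n>d$. This was proved by Browning, Le Boudec and Sawin \cite{BLS}, apart from the case of cubic surfaces, which Browning and Zanoli \cite{BZ} have since settled. For the much thinner family $\F=(x_1^d,\ldots,x_n^d)$, Br\"udern and Dietmann \cite{BD} reached the same conclusion when $n\ge3d+2$. For an arbitrary $\F$, the theorem of Birch \cite{Bi} covers all non-singular members once $n>(d-1)2^d$ (see \cite{DW} for recent refinements).

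Another way of thinning the family is to restrict the coefficients to
\[
\mathfrak A(A;P)=\{\a\in\Z^N:\ P(\a)=0,\ |\a|\le A\},
\]
where $P$ is a non-singular form of degree $k$. For the vector of all monomials and $k\le d$, Yeon \cite{Ye} established the Hasse principle for almost all $\a\in\mathfrak A(A;P)$ when $n\ge32d+17$ and $d\ge14$. Flores Galiote and Yeon \cite{FY} improved this to $n>24d$ for $d\ge17$. Local solubility in these sets was studied by Lee, Lee and Yeon \cite{LLY}.

Our purpose is to treat \emph{every} base-point-free $\F$, with or without such a constraint, under the hypothesis
\begin{equation}\label{hyp}
n\ge d+2\log n+12 .
\end{equation}
Thus $d+O(\log d)$ variables suffice in all of these problems. When $d=17$, for instance, we need $37$ variables, where \cite{FY} needs $409$. We do not treat the remaining values of $n>d$, and we obtain no explicit rate of decay for the proportion of exceptions.

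The difficulty is the following. To count solutions of size $X$ in mean square over coefficients of size $A$, one has to understand the lattices $\{\a:f_{\a}(\x)=f_{\a}(\y)=0\}$. For the vector of all monomials, these contain many short vectors, which come from syzygies of degree one. A general $\F$ has no syzygies of degree less than $d$, and the trivial bound for the successive minima is useful only when $A\ge X^{2d}$. This is the condition imposed in the lattice counting problem of \cite{FY}. We are able to work with $A\ge X^{2\log n+9}$. The crucial ingredient is Lemma \ref{main}, which bounds the number of $\x$ giving rise to a lopsided lattice. Its proof applies the determinant method to a flag variety, and uses Ramsey's theorem to descend through all dimensions with a single auxiliary modulus.

Some definitions are needed before we state the theorems. We call $P$ \emph{admissible} if it is either the zero polynomial, in which case we put $k=0$, or a non-singular integral form of degree $k\ge2$ in $N\ge3nk2^k$ variables. In the second case, \cite{Bi} shows that $\#\mathfrak A(A;P)\asymp A^{N-k}$ unless $P$ has no non-trivial integer zero. Let $\mathcal X$ be the set of primitive $\x\in\Z^n$ with $X/2<|\x|\le X$, and put
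\[
\mathcal I_{\a}(X)=\#\{\x\in\mathcal X:\ f_{\a}(\x)=0\}.
\]
As in \cite{BLS,Ye,FY}, we compare this with a product of truncated local densities. Write
\[
\sigma(\a;q)=q^{1-n}\#\{\x\bmod q:\ \gcd(\x,q)=1,\ f_{\a}(\x)\equiv0\bmod q\}
\]
and $\psi(t)=(\sin(\pi t)/\pi t)^2$. For $w\in\N$, define
\[
\mathfrak S_{\a}(w)=\sigma(\a;w!)\prod_{p>w}(1-p^{-n}),\qquad
\mathfrak J_{\a}(w)=\int_{1/2<|\t|\le1}w\,\psi\bigl(wA^{-1}f_{\a}(\t)\bigr)\,d\t .
\]
In the three theorems below, $\F$ is base-point-free, $P$ is admissible, and \eqref{hyp} holds.

\begin{te}\label{T1}
Suppose that $1\le X^{2\log n+9}\le A$. Then
\begin{equation}\label{first}
\sum_{\a\in\mathfrak A(A;P)}\mathcal I_{\a}(X)\ll A^{N-k-1}X^{n-d}.
\end{equation}
If in addition $X=X(A)$ satisfies $X^{n-d}/A\to\infty$, then
\[
\lim_{w\to\infty}\ \limsup_{A\to\infty}\ A^{k-N}\sum_{\a\in\mathfrak A(A;P)}
\bigl|AX^{d-n}\mathcal I_{\a}(X)-\mathfrak S_{\a}(w)\mathfrak J_{\a}(w)\bigr|=0.
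\]
\end{te}

\begin{te}\label{T2}
For every $\eps>0$ there exist $\kappa>0$ and $w_0$ such that the following holds for each fixed $w\in\N$. Among the $\a\in\mathfrak A(A;P)$ for which $f_{\a}$ has non-trivial zeros over $\R$ and over $\Q_p$ for all $p\le w_0$, at most $(\eps+o(1))A^{N-k}$ satisfy $\mathfrak S_{\a}(w)\mathfrak J_{\a}(w)\le\kappa$.
\end{te}

These combine to give our main result.

\begin{te}\label{T3}
The equation $f_{\a}(\x)=0$ satisfies the Hasse principle for all but $o(A^{N-k})$ vectors $\a\in\mathfrak A(A;P)$. More precisely, let $\Omega=\Omega(A)\to\infty$. Then, with $o(A^{N-k})$ exceptions, each everywhere locally soluble equation has a non-zero integer solution, and its smallest such solution satisfies
\[
\Omega^{-1}A^{1/(n-d)}\le|\x|\le\Omega A^{1/(n-d)}.
\]
\end{te}

\begin{proof}
We may assume that $\Omega\le\log A$, so that Theorem \ref{T1} applies with $X=\Omega A^{1/(n-d)}$. Given $\eps$, take $\kappa$ and $w_0$ from Theorem \ref{T2}. Choose $w$ so that the upper limit in Theorem \ref{T1} is less than $\eps\kappa$. Among the $\a$ for which the equation is soluble over $\R$ and over $\Q_p$ for $p\le w_0$, at most $(2\eps+o(1))A^{N-k}$ then have $\mathcal I_{\a}(X)=0$. This gives solubility and the upper bound. The lower bound follows on summing \eqref{first} over the powers of two $X\le2\Omega^{-1}A^{1/(n-d)}$.
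\end{proof}

\begin{coro}\label{C}
Suppose that \eqref{hyp} holds.

{\rm (i)} For any base-point-free $\F$, the proportion of $\a\in\Z^N$ with $|\a|\le A$ for which $f_{\a}$ has a non-trivial rational zero converges to $\delta_\infty\prod_p\delta_p>0$. Here $\delta_\infty$ and $\delta_p$ are the probabilities of local solubility for $\a\in[-1,1]^N$ and $\a\in\Z_p^N$.

{\rm (ii)} If $\F$ is the vector of all monomials and $d\ge7$, then Theorem \ref{T3} holds for every non-singular $P$ of degree $2\le k\le d$.
\end{coro}

\begin{proof}
Solubility at a given place is a locally constant condition on $\a$ away from the hypersurface $\Disc f_{\a}=0$. Hence the vectors soluble at $\infty$ and at all $p\le w_0$ have density $\delta_\infty\prod_{p\le w_0}\delta_p$, and the convergence in (i) follows from the preceding proof. At a rational point where the Jacobian matrix of $\F$ has rank $n$, some $f_{\a}$ has a non-singular zero, so each factor is positive. By \eqref{modp} below we have $\delta_p=1+O(p^{-3})$, so the product is positive. In (ii) one has $n\ge26$, and therefore
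\[
N=\frac nd\prod_{i=1}^{d-1}\Bigl(1+\frac ni\Bigr)\ge\frac nd\cdot\frac{n^6}{720}\cdot2^{d-7}\ge3nd2^d.\qedhere
\]
\end{proof}

\subsection{Notation}
We write $|\cdot|$ for the supremum norm, $|\cdot|_2$ for the Euclidean norm, and $\|\cdot\|$ for the distance to the nearest integer vector in the supremum norm. The height $H(\omega)$ of a subspace $\omega\subset\Q^n$ is the covolume of $\omega\cap\Z^n$, or equivalently the Euclidean norm of a primitive Pl\"ucker vector of $\omega$. Logarithms are natural, $\ell=\log n$, and $e(t)=e^{2\pi it}$. Outside Section \ref{s3}, implied constants may depend on $\F$ and $P$.

\section{Auxiliary lemmas}

We begin with an estimate from the geometry of numbers.

\begin{lem}\label{gon}
Let $\u_1,\ldots,\u_s\in\Z^n$ span the subspace $\Pi\ne0$, and let $B>0$. Let $\mathcal E$ be the set of $\boldsymbol\alpha\in(\R/\Z)^s$ for which $\sum\alpha_i\u_i$ lies within Euclidean distance $1/B$ of $\Z^n$. Let $\omega\supset\Pi$ be the span of the integer vectors within distance $1/B$ of $\Pi\otimes\R$. Then
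\[
\mes\mathcal E\ll_nB^{-\dim\omega}H(\omega)^{-1}\quad\text{and}\quad H(\omega)\le B^{\dim\Pi-\dim\omega}H(\Pi).
\]
\end{lem}

\begin{proof}
The orthogonal projection of $\omega\cap\Z^n$ to $\Pi^\perp$ is a lattice of rank $j=\dim\omega-\dim\Pi$ and covolume $H(\omega)/H(\Pi)$. It contains $j$ independent vectors of length at most $1/B$. Hence its covolume is at most $B^{-j}$, and it has $O(B^{-j}H(\Pi)/H(\omega))$ points of length at most $1/B$. The map $\boldsymbol\alpha\mapsto\sum\alpha_i\u_i$ is a homomorphism onto the torus $(\Pi\otimes\R)/(\Pi\cap\Z^n)$, which has volume $H(\Pi)$. The image of $\mathcal E$ is covered by balls of radius $1/B$, one for each of the points just counted, and the lemma follows.
\end{proof}

Next we record the geometric sieve.

\begin{lem}\label{sieve}
Suppose that $g_1,\ldots,g_s\in\Z[x_1,\ldots,x_m]$ define a subvariety of $\C^m$ of codimension at least $c\ge2$. For $X,M\ge2$, the number of $\x\in\Z^m$ with $|\x|\le X$ for which some prime $p>M$ divides every $g_i(\x)$ is $O(X^mM^{1-c}+X^{m-c+1})$. The implied constant depends on the $g_i$.
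\end{lem}

\begin{proof}
See \cite[Theorem 3.3]{Bh}.
\end{proof}

Fix a smooth compactly supported $\varpi\ge0$ on $\R^N$ with $\varpi\ge1$ on $[-1,1]^N$. For $\a\in\Z^N$ and $\bth\in\R^N$, put
\[
\mu(\a)=A^{k-N}\varpi(\a/A)1_{P(\a)=0},\qquad\widehat\mu(\bth)=\sum_{\a}\mu(\a)e(\langle\a,\bth\rangle).
\]
By Birch's theorem with congruence conditions \cite{Bi,Sk}, the image of $\mu$ under $\a\mapsto(\a/A,\a)$ converges weakly, as $A\to\infty$, to a finite measure $\mu_\infty\times\prod_p\mu_p$ on $\R^N\times\prod_p\Z_p^N$. Here $\mu_v$ is the usual local density measure on $\{P=0\}$, weighted by $\varpi$ when $v=\infty$. It vanishes on proper subvarieties of $\{P=0\}$. For large $p$, the measure $\mu_p$ has total mass $1+O(p^{-2})$. It gives mass at most $p^{1-N}$ to each non-zero class modulo $p$, and mass $O(p^{-2})$ to the zero class. When $P$ is the zero polynomial, all of this is clear with Haar measures in place of the $\mu_v$.

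\begin{lem}\label{fourier}
Let $P$ be admissible, $A\ge1$ and $h(\bth)=\min_{q\in\N}\max\{q,A\|q\bth\|\}$. Then $\widehat\mu(\bth)\ll h(\bth)^{-2n-1}$.
\end{lem}

\begin{proof}
For the zero polynomial this is Poisson summation. Otherwise $\widehat\mu(\bth)=A^{k-N}\int_0^1S(\gamma)\,d\gamma$, where $S(\gamma)=\sum_{\a}\varpi(\a/A)e(\gamma P(\a)+\langle\a,\bth\rangle)$. Let $Q=Q(\gamma)$ be the minimum of $\max\{q,A^k\|q\gamma\|\}$. For a minimising $q$, write $\gamma=b/q+\beta$ with $(b,q)=1$ and $|q\beta|=\|q\gamma\|$. By Poisson summation,
\begin{equation}\label{poisson}
S(\gamma)=A^N\sum_{\m\in\Z^N}S_{q,b}(\m)\int\varpi(\t)\,e\bigl(A^k\beta P(\t)+A\langle\t,\bth-\m/q\rangle\bigr)d\t,
\end{equation}
where $S_{q,b}(\m)=q^{-N}\sum_{\u\bmod q}e((bP(\u)+\langle\u,\m\rangle)/q)$. Integration by parts bounds the integral by $O_j((1+A|q\bth-\m|/Q)^{-j})$ for every $j$.

Put $\sigma_0=N/((k-1)2^{k-1})$, so that $\sigma_0\ge6n$. By \cite[Lemmas 4.3, 5.2 and 5.4], one has $S(\gamma)\ll A^{N+\eps}Q^{-\sigma_0}$ and $S_{q,b}(\m)\ll q^{-\sigma_0+\eps}$, and the integral is $O((1+A^k|\beta|)^{-\sigma_0+\eps})$. These bounds are uniform in the linear phases, which Weyl differencing removes, and so the weight may be inserted by Fourier inversion. We use the first bound when $Q\ge A^{1/4}$. When $Q<A^{1/4}$, all but one of the terms in \eqref{poisson} are negligible, and we use the other two. In either case $S(\gamma)\ll A^NQ^{1-6n}$.

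Write $h=h(\bth)\le A$. The set of $\gamma$ with $Q(\gamma)\le R$ has measure $O(R^2A^{-k})$. Hence the $\gamma$ with $Q\ge h^{1/2}$ contribute $O(h^{-(6n-3)/2})$ to $\widehat\mu(\bth)$. For the remaining $\gamma$ we have $q<h$, so $A\|q\bth\|\ge h$, and \eqref{poisson} gives $S(\gamma)\ll_jA^Nh^{-j/2}$ for every large $j$.
\end{proof}

Our last lemma is geometric. Let $\G$ be a base-point-free vector of $n$ forms of degree $d$ in $n$ variables, and let $1\le r\le n-1$. Using Pl\"ucker coordinates $\bpi$, we regard
\[
\mathcal F=\{([\x],\omega):\ \omega\subset\C^n,\ \dim\omega=r+1,\ \G(\x)\in\omega\}
\]
as a subvariety of a product of two projective spaces, with hyperplane classes $h_1$ and $h_2$. It is a Grassmann bundle over $\P^{n-1}$, so it is irreducible and has dimension at most $n^2$. The \emph{base} of a subvariety of $\mathcal F$ is its image in $\P^{n-1}$.

\begin{lem}\label{volume}
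Let $Y\subset\mathcal F$ be irreducible. Suppose that its base has dimension $m$, and that its generic fibre over the base has dimension $j$ and degree $\delta$. Then, for $0<\tau<1$,
\[
\frac{(d\tau h_1+(1-\tau)h_2)^{m+j}\cdot Y}{(m+j)!}\ge\tau^r\,\frac{d^m}{m!}\cdot\frac{(1-\tau)^j\delta}{j!}.
\]
\end{lem}

\begin{proof}
Let $\eta$ and $\zeta$ be the pull-backs of the Fubini--Study forms under $\G(\x)$ and $\bpi$. They represent $dh_1$ and $h_2$, and we identify them with Hermitian forms. Let $\v$ be a unit vector proportional to $\G(\x)$. A tangent vector to $\mathcal F$ induces $\dot\v\in\v^\perp$ and $\dot\omega\in\operatorname{Hom}(\omega,\omega^\perp)$, and $\dot\omega(\v)$ is the component of $\dot\v$ in $\omega^\perp$. Up to a common constant, $\eta=|\dot\v|_2^2$ and $\zeta$ is the squared Hilbert--Schmidt norm of $\dot\omega$. Thus
\[
\eta=\mathsf A+\mathsf B,\qquad\zeta=\mathsf B+\mathsf C,
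\]
where $\mathsf A$, $\mathsf B$, $\mathsf C$ are the squared norms of the component of $\dot\v$ in $\omega\cap\v^\perp$, of $\dot\omega(\v)$, and of the restriction of $\dot\omega$ to $\omega\cap\v^\perp$. These forms are positive semidefinite, and $\mathsf A$ has rank at most $r$.

Let $T$ be the tangent space of $Y$ at a general point, and let $T_0$ be the tangent space of the fibre. The forms $\mathsf A$ and $\mathsf B$ descend to $T/T_0$, while $\mathsf C=\zeta$ is positive definite on $T_0$. Since the Schur complement of $\mathsf C|_{T_0}$ in $\mathsf C|_T$ is positive semidefinite,
\[
\det\nolimits_T\bigl(\tau\eta+(1-\tau)\zeta\bigr)=\det\nolimits_T\bigl(\tau\mathsf A+\mathsf B+(1-\tau)\mathsf C\bigr)
\ge(1-\tau)^j\det\nolimits_{T_0}(\zeta)\det\nolimits_{T/T_0}(\tau\mathsf A+\mathsf B).
\]
We have $0\le\mathsf A\le\eta$ and $\operatorname{rank}\mathsf A\le r$, so the last determinant is at least $\tau^r\det_{T/T_0}(\eta)$. Therefore
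\[
\frac{(\tau\eta+(1-\tau)\zeta)^{m+j}}{(m+j)!}\ge\tau^r(1-\tau)^j\,\frac{\eta^m}{m!}\wedge\frac{\zeta^j}{j!}
\]
almost everywhere on $Y$. We conclude by integrating, since $\int_Y\eta^m\wedge\zeta^j$ is $d^m\delta$ times the degree of the base.
\end{proof}

\section{A lattice counting problem}\label{s3}

This section is devoted to the following estimate. Its uniformity in $\G$ will be essential.

\begin{lem}\label{main}
Let $n\ge3$ and $1\le r\le n-1$, and let $\tau\in(0,1)$ be rational. Let $\G$ be a base-point-free vector of $n$ rational forms of degree $d$ in $n$ variables. For $X\ge1$ and $Z>0$, the number of primitive $\x\in\Z^n$ with $|\x|\le X$ for which $\G(\x)$ lies in a subspace of $\Q^n$ of dimension $r+1$ and height at most $X^d/Z$ is
\[
\ll X^{\,n+1+r\log(1/\tau)}\,Z^{-(1-\tau)(n-2)/d}.
\]
The implied constant depends only on $n$, $d$ and $\tau$.
\end{lem}

The exponent $(n-2)/d$ is the natural one. When $\G=(x_1^d,\ldots,x_n^d)$ and $r=1$, the points $(x_1,t\y)$ with $t\asymp Z^{1/d}$ and $|\y|\asymp XZ^{-1/d}$ already number about $X^nZ^{-(n-2)/d}$.

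We use Heath-Brown's $p$-adic form \cite{HB} of the determinant method of Bombieri and Pila \cite{BP}. The use of several primes at once, and the comparison of auxiliary hypersurfaces whose moduli differ by one prime, are due to Salberger \cite{Sa}. Estimating average orders of vanishing through volumes is familiar from Diophantine approximation (see \cite{MR}).

We first choose some parameters. We may suppose that $X$ is large, and that $Z=X^{d\theta}$ with $0\le\theta\le1$. Put $E=10n$ and $\kappa=r\log(1/\tau)$. Let $\lambda$ be the least multiple of $1/E$ with $\lambda\ge1-(1-\tau)\theta$, so that $\tau\le\lambda\le1$. It suffices to prove the bound
\begin{equation}\label{goal}
O\bigl(X^{n+9/10+\kappa-(n-2)(1-\lambda)}\bigr).
\end{equation}
This is trivial unless $\kappa<(n-2)(1-\lambda)$, which we now assume. Then $m_0=\lceil\kappa/(1-\lambda)\rceil$ satisfies $1\le m_0\le n-2$ and $\lambda^{m_0}\le\tau^r$. Put
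\[
u_1=\tfrac{14}5,\qquad u_i=1\quad(2\le i\le m_0),\qquad u_i=\lambda\quad(m_0<i\le n-1).
\]
Each $Eu_i$ is a positive integer, and
\begin{equation}\label{U}
U:=u_1+\cdots+u_{n-1}\le n+\tfrac45+\kappa-(n-2)(1-\lambda).
\end{equation}
Moreover,
\begin{equation}\label{prod}
u_1\cdots u_m=\tfrac{14}5\quad(m\le m_0),\qquad\tau^ru_1\cdots u_m\ge\tfrac{14}5\lambda^m\quad(m>m_0).
\end{equation}

By symmetry, it is enough to count the $\x$ with $x_1>0$. For each of these, choose one subspace as in the lemma, with primitive Pl\"ucker vector $\bpi$. Let $\mathcal S\subset\mathcal F$ be the resulting set of points $z=(\x,\bpi)$, and write $\bxi=(x_2/x_1,\ldots,x_n/x_1)$. For $1\le i\le n-1$, define
\[
L_i(\bxi;t)=\frac1{(i-1)!}\Bigl(\frac{\partial}{\partial t}\Bigr)^{i-1}\bigl(\xi_1+\xi_2t+\cdots+\xi_{n-1}t^{n-2}\bigr).
\]
For integral $t$, these linear forms in $\bxi$ are integral and have determinant $1$. Given an integer $\Theta$ and a square-free $q$ coprime to $x_1$, the \emph{$q$-class} of $z$ is the list of the residues $L_i(\bxi;\Theta)\bmod q^{Eu_i}$. There are $q^{EU}$ such classes.

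We say that an irreducible complex subvariety $Y\subset\mathcal F$ has \emph{complexity} at most $D$ if its bihomogeneous ideal $I(Y)$ is generated in total degree at most $D$. We use two standard facts about ideals generated in bounded degree, in a bounded number of variables over an arbitrary field. Their minimal primes are bounded in number and are generated in bounded degree \cite{vS}. They have Gr\"obner bases of bounded degree \cite{Du}, so in the graded or bigraded case only finitely many Hilbert functions occur. In particular, $\mathcal F$ has complexity $O(1)$, uniformly in $\G$.

\begin{lem}\label{step}
Let $Y\subset\mathcal F$ have complexity at most $D$ and a base of dimension $m\ge1$. One can attach to $Y$ a bidegree $(D_1,D_2)$ and a form $g_Y\notin I(Y)$, all degrees being $O_D(1)$. To each $z\in\mathcal S\cap Y$ with $g_Y(z)\ne0$, one can also attach a non-zero polynomial $\Delta_{Y,z}\in x_1\Z[t]$ of degree at most $n^2$, with coefficients of size at most $X^{O_D(1)}$. These data have the following property when $X$ is large in terms of $D$.

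Let $\Theta\in\Z$, and let $q\ge X^{1/E}$ be square-free. Then the points $z\in\mathcal S\cap Y$ in any one $q$-class which satisfy
\begin{equation}\label{goodz}
g_Y(z)\ne0\quad\text{and}\quad\gcd(q,\Delta_{Y,z}(\Theta))=1
\end{equation}
are all zeros of one form of bidegree $(D_1,D_2)$ that does not belong to $I(Y)$.
\end{lem}

\begin{proof}
If some form of degree at most $D$ vanishes on $\mathcal S\cap Y$ but not on $Y$, we take it for $g_Y$, and there is nothing to prove. Otherwise, each graded piece of $I(Y)$ of degree at most $D$ is the space of forms vanishing on $\mathcal S\cap Y$. By Cramer's rule, $I(Y)$ is then generated by $O_D(1)$ integral forms of degree at most $D$, with coefficients of size at most $X^{O_D(1)}$. Those not involving $\bpi$ generate the ideal of the base $V$.

We next choose the bidegree. Let $s$ be a large multiple of the denominator of $\tau$, and put
\[
(D_1,D_2,\Lambda)=\begin{cases}(s,\,0,\,s)&\text{if }m\le m_0,\\(d\tau s,\,(1-\tau)s,\,d\lambda s)&\text{if }m>m_0.\end{cases}
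\]
Monomials of bidegree $(D_1,D_2)$ have absolute value at most $X^\Lambda$ on $\mathcal S$. Let $R$ be the Hilbert function of $Y$ at $(D_1,D_2)$, and let $\rho$ be the Hilbert function at $D_2$ of the generic fibre of $Y\to V$. In the first case $\rho=1$ and $R\ge s^m/m!$. In the second, Lemma \ref{volume} gives $R/\rho\ge(1-o(1))\tau^r(ds)^m/m!$ as $s\to\infty$. By \eqref{prod}, in both cases
\[
m!\,u_1\cdots u_m\,R/\rho\ge\bigl(\tfrac{14}5-o(1)\bigr)\Lambda^m.
\]
Now $(1+1/m)^m<14/5$, and only finitely many Hilbert functions occur. We can therefore fix $s=O_D(1)$ so that
\begin{equation}\label{gain}
\frac m{m+1}\bigl(m!\,u_1\cdots u_m\,R/\rho\bigr)^{1/m}-U\ge\Lambda+1.
\end{equation}

The part of the coordinate ring of $Y$ of degree $D_2$ in $\bpi$ is a module of generic rank $\rho$ over the coordinate ring of $V$. It is generated by the monomials of degree $D_2$ in $\bpi$, and the generators of $I(Y)$ supply a matrix of relations. Let $g_1(\x)$ be a minor of this matrix, of the largest possible size, that does not vanish on $V$. (The empty minor is $1$.) By Cramer's rule, there are monomials $M_1(\bpi),\ldots,M_\rho(\bpi)$ such that
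\begin{equation}\label{span}
g_1(\x)M(\bpi)\in\Z[\x]M_1+\cdots+\Z[\x]M_\rho+I(Y)
\end{equation}
for every monomial $M$ of degree $D_2$.

Choose generators $Q_1,\ldots,Q_{n-1-m}$ of $I(V)$ whose Jacobian matrix with respect to $x_2,\ldots,x_n$ has a maximal minor $g_2$ not vanishing on $V$. Put $g_Y=g_1g_2$. Let $J(\bxi;t)$ be the Jacobian determinant of
\[
\bxi\mapsto\bigl(Q_1(1,\bxi),\ldots,Q_{n-1-m}(1,\bxi),L_1(\bxi;t),\ldots,L_m(\bxi;t)\bigr).
\]
If $g_2(\x)\neq0$, the differentials of the $Q_i(1,\bxi)$ have a common kernel of dimension $m$. Regard its elements as polynomials in $t$ of degree at most $n-2$. Then $J(\bxi;t)$ is a non-zero multiple of the Wronskian of a basis of this kernel, so it is a non-zero polynomial in $t$. We put $\Delta_{Y,z}(t)=x_1^Cg_1(\x)J(\bxi;t)$, with $C=O_D(1)$ large enough that this lies in $x_1\Z[t]$.

Now take $R$ monomials of bidegree $(D_1,D_2)$ that are independent modulo $I(Y)$. Take also points $z^{(1)},\ldots,z^{(R)}$ of $\mathcal S\cap Y$ in one $q$-class, all satisfying \eqref{goodz}. It suffices to show that the determinant $\mathcal D$ of the values of these monomials at these points is always zero.

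Let $p\mid q$, and put $y_i=L_i(\bxi-\bxi^{(1)};\Theta)$ for $i\le m$. At each of our points we have $\bxi\equiv\bxi^{(1)}\bmod p$ and $p^{Eu_i}\mid y_i$. Since $J(\bxi^{(1)};\Theta)$ is a $p$-adic unit, the inverse function theorem expresses $\bxi$ at all of these points by one vector of power series in $\Z_p[[y_1,\ldots,y_m]]$. In this ring $g_1(1,\bxi)$ is a unit. By \eqref{span}, each of our $R$ monomials, as a function on the $R$ points, is therefore a convergent $\Z_p$-linear combination of the functions
\[
x_1^{D_1}M_j(\bpi)\,y_1^{c_1}\cdots y_m^{c_m}\qquad(1\le j\le\rho,\ c_i\ge0).
\]
Give this function the weight $\sum u_ic_i$. A function of weight $v$ has values divisible by $p^{Ev}$, and at most $\rho(v+U)^m/(m!\,u_1\cdots u_m)$ functions have weight at most $v$. We expand $\mathcal D$ by multilinearity, and note that terms with a repeated function vanish. Using \eqref{gain}, we obtain
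\[
v_p(\mathcal D)\ge E\sum_{i=1}^R\Bigl(\bigl(m!\,u_1\cdots u_m\,i/\rho\bigr)^{1/m}-U\Bigr)\ge ER(\Lambda+1).
\]
This holds for every $p\mid q$, so either $\mathcal D=0$ or $|\mathcal D|\ge X^{R(\Lambda+1)}$. On the other hand, $|\mathcal D|\le R!\,X^{R\Lambda}$. Hence $\mathcal D=0$ once $X>R$.
\end{proof}

Lemma \ref{step} cannot simply be iterated with a fixed modulus, because the variety produced from a $q$-class may fail \eqref{goodz} at the primes dividing $q$. We overcome this by finding a variety that is produced by many different moduli at once.

\begin{proof}[Proof of Lemma \ref{main}]
Fix the data of Lemma \ref{step} once for each $Y$. Consider the strictly decreasing chains $\mathcal F=Y_0\supset Y_1\supset\cdots$ in which $Y_{i+1}$ is an irreducible component of the zero set in $Y_i$ either of $g_{Y_i}$, or of some space of forms of the bidegree attached to $Y_i$. Such chains have length at most $n^2$, so all their members have complexity $O(1)$. Hence there are integers $C,M=O(1)$ such that, for these varieties, the spaces of forms of the attached bidegrees have dimension at most $M$, and all $\Delta_{Y,z}$ have coefficients of size at most $X^C$. Take $\Theta=\lceil X^C\rceil+2$. Then
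\[
0<|\Delta_{Y,z}(\Theta)|\le X^{O(1)}.
\]

Put $\nu=10(n+1)M$. Let $\mathcal P_0$ be a set of $T$ primes in $[X^{1/(E\nu)},2X^{1/(E\nu)}]$, where $T$ is a large constant. Each $\Delta_{Y,z}(\Theta)$ is divisible by $O(1)$ of these primes, and this bound is independent of $T$. For $I\subset\mathcal P_0$, write $q_I=\prod_{p\in I}p$.

Fix $z\in\mathcal S$. We construct a chain as above, all of whose members contain $z$, together with sets $\mathcal P_0\supset\mathcal P_1\supset\cdots$. We stop when the base of $Y_i$ is a point. Suppose that this has not yet happened. If $g_{Y_i}(z)=0$, let $Y_{i+1}$ be a component through $z$ of $Y_i\cap\{g_{Y_i}=0\}$, and put $\mathcal P_{i+1}=\mathcal P_i$.

Otherwise, let $\mathcal P'$ consist of the primes in $\mathcal P_i$ that do not divide $\Delta_{Y_i,z}(\Theta)$. For $I\subset\mathcal P'$, consider the points of $\mathcal S\cap Y_i$ which satisfy \eqref{goodz} with $q=q_I$ and lie in the $q_I$-class of $z$. Let $\mathcal J(I)$ be the space of forms of the attached bidegree that vanish at all of these points. This space depends only on $Y_i$, $I$ and the $q_I$-class of $z$. Its members vanish at $z$, and it increases with $I$. By Lemma \ref{step}, it is not contained in $I(Y_i)$ when $\#I\ge\nu$.

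By Ramsey's theorem, there is a subset $\mathcal P_{i+1}\subset\mathcal P'$ such that $\dim\mathcal J(I)$ depends only on $\#I$, for $I\subset\mathcal P_{i+1}$ with $\nu\le\#I\le\nu+M$. This subset may be taken of any prescribed size if $\mathcal P_i$ is large enough. The $M+1$ dimensions form a non-decreasing sequence in $[1,M]$, so they agree at two consecutive cardinalities $\nu_i$ and $\nu_i+1$. It follows that $\mathcal J(I)=\mathcal J(I\cup I')=\mathcal J(I')$ whenever two $\nu_i$-element subsets $I,I'$ of $\mathcal P_{i+1}$ differ in one prime. Consequently $\mathcal J(I)$ is the \emph{same space for every} $\nu_i$-element subset $I$ of $\mathcal P_{i+1}$. Let $Y_{i+1}$ be a component through $z$ of the zero set of this space in $Y_i$.

There are at most $n^2$ steps. We can therefore choose $T=O(1)$ so that, for every $z$, the last of the sets $\mathcal P_i$ contains a set $I^*$ of $\nu+M$ primes. At each step of the second kind, we may compute the space $\mathcal J(I)$ by taking for $I$ the $\nu_i$ smallest primes of $I^*$. Thus, once $I^*$ and the $q_{I^*}$-class of $z$ are given, the chain is determined by $O(1)$ further choices: the kind of each step, the numbers $\nu_i$, and the components selected. The base of the last member of the chain determines $\x$. Since there are $O(1)$ sets $I^*$, and $U\le n+1$, we conclude that
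\[
\#\mathcal S\ll\max_{I^*}q_{I^*}^{EU}\ll X^{U(1+M/\nu)}\le X^{U+1/10}.
\]
In view of \eqref{U}, this proves \eqref{goal}.
\end{proof}

\section{Bounds for large moduli}

From now on we assume \eqref{hyp}. Fix a base-point-free vector $\G$ consisting of $n$ integral linear combinations of $F_1,\ldots,F_N$; a sufficiently general choice will do. For $\x\in\mathcal X$ one has $|\G(\x)|\asymp X^d$, and the Nullstellensatz shows that the coordinates of $\G(\x)$ have greatest common divisor $O(1)$.

We write $\mathcal E(\x;B)$ for the set in Lemma \ref{gon} attached to $\G(\x)$, and $\mathcal E(\x,\y;B)$ for the set attached to the pair $\G(\x),\G(\y)$. In this section we suppose that
\[
B\gg X^{2\ell+8}.
\]
We shall mostly apply Lemma \ref{main} with $\tau=1/n$. Its bound then implies
\begin{equation}\label{use}
O\bigl(X^{n+1+r\ell}Z^{-\gamma}\bigr)\quad\text{for all }Z>0\text{ and }1\le\gamma\le(n-3)/d.
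\end{equation}

\begin{lem}\label{single}
For any $\mathcal Y\subset\mathcal X$, one has $\sum_{\x\in\mathcal Y}\mes\mathcal E(\x;B)\ll B^{-1}X^{-d}(\#\mathcal Y+X^{n-1})$.
\end{lem}

\begin{proof}
Apply Lemma \ref{gon}. If $\dim\omega=1$, then the measure is $O(B^{-1}X^{-d})$. If $\dim\omega=r+1\ge2$, we divide into $O(\log2X)$ ranges $H(\omega)\asymp X^d/Z$. By \eqref{use} with $\gamma=1$, each range contributes $O(B^{-r-1}X^{n-d+1+r\ell})$, which is acceptable.
\end{proof}

Before turning to pairs, we discard some points, as is done for the complete linear system in \cite{BZ,Za}. Call $\y\in\mathcal X$ \emph{regular} if $\G(\y)$ lies in no two-dimensional subspace of height at most $X^{d-13/4}$. Since $1+\log3<\frac23\cdot\frac{13}4$, Lemma \ref{main} with $\tau=1/3$ shows that all but $o(X^n)$ points are regular.

\begin{lem}\label{project}
Let $\y$ be regular, and let $r\ge1$, $Z>0$ and $1\le\gamma\le(n-3)/d$. The number of $\x\in\mathcal X$ for which $\G(\x)$ and $\G(\y)$ lie in a common subspace $\omega$ of dimension $r+1$ and height at most $X^{2d}/Z$ is
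\[
\ll X^{n+1+r\ell}\bigl(ZX^{-13r/4}\bigr)^{-\gamma}.
\]
\end{lem}

\begin{proof}
Let $\v$ be a primitive vector proportional to $\G(\y)$, and let $\Gamma$ be the orthogonal projection of $\Z^n$ to $\v^\perp$. A primitive vector of $\Gamma$ has length $H(\Pi)/|\v|_2$ for some two-dimensional subspace $\Pi\ni\v$. By regularity, this length is $\gg X^{-13/4}$. The lattice dual to $\Gamma$ is $\Z^n\cap\v^\perp$. By transference \cite[Chapter VIII, Theorem VI]{Ca}, it contains independent vectors $\b_1,\ldots,\b_{n-1}$ of length $O(X^{13/4})$.

Let $\mathsf M$ be the invertible matrix with rows $\b_1,\ldots,\b_{n-1},\v$. The space $\mathsf M\omega$ is the direct sum of the last coordinate axis and the image of $\omega$ under the first $n-1$ rows. These rows map the projection of $\omega\cap\Z^n$ to $\v^\perp$ injectively into $\Z^{n-1}$, and that projection has rank $r$ and covolume $H(\omega)/|\v|_2$. Therefore
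\[
H(\mathsf M\omega)\ll X^{13r/4}H(\omega)/|\v|_2\ll X^{d+13r/4}/Z.
\]
We now apply \eqref{use} to the base-point-free vector $\mathsf M\G$.
\end{proof}

For a pair $\x,\y\in\mathcal X$, let $\Pi$ and $\omega$ be the subspaces in Lemma \ref{gon} attached to $\G(\x),\G(\y)$. When $\dim\Pi=2$, we define the \emph{modulus} of the pair to be
\[
\mathcal G(\x,\y)=\frac{X^{2d}}{H(\Pi)}=\frac{g(\x,\y)\,X^{2d}}{|\G(\x)\wedge\G(\y)|_2},
\]
where $g(\x,\y)$ is the greatest common divisor of the coordinates of $\G(\x)\wedge\G(\y)$. Call the pair \emph{ordinary} if $\dim\Pi=2$, $\omega=\Pi$ and $\mathcal G(\x,\y)\le X^{(n-4)/2}$. For an ordinary pair, Lemma \ref{gon} gives
\begin{equation}\label{ordinary}
\mes\mathcal E(\x,\y;B)\ll B^{-2}X^{-2d}\,\mathcal G(\x,\y).
\end{equation}

\begin{lem}\label{large}
For large $X$, the sum of $\mes\mathcal E(\x,\y;B)$ over the non-ordinary pairs with $\y$ regular is
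\[
\ll B^{-2}X^{2n-2d-1/4}+B^{-1}X^{n-d}.
\]
\end{lem}

\begin{proof}
Suppose first that $\dim\Pi=1$. There are $O(X^n)$ such pairs, since $\G$ defines a finite morphism. Regularity forces $\omega=\Pi$, so each pair contributes $O(B^{-1}X^{-d})$.

Suppose next that $\dim\omega=r+1\ge3$. We divide into $O(\log X)$ ranges $H(\omega)\asymp X^{2d}/Z$. By Lemma \ref{gon}, and Lemma \ref{project} with $\gamma=1$, each range contributes
\[
\ll B^{-2}X^{2n-2d}\cdot X^{1+r(\ell+13/4)}B^{1-r}\ll B^{-2}X^{2n-2d-1/2}.
\]

Finally, suppose that $\omega=\Pi$ has dimension $2$, and that $\mathcal G(\x,\y)\asymp Z\ge X^{(n-4)/2}$. On taking $\gamma=(n-3)/d$, we obtain a contribution
\[
\ll B^{-2}X^{2n-2d+\ell+17/4}\bigl(ZX^{-13/4}\bigr)^{-(n-d-3)/d}.
\]
By \eqref{hyp}, we have $ZX^{-13/4}\ge X^{d/2}$ and $(n-d-3)/2\ge\ell+9/2$. The sum over dyadic $Z$ is therefore $O(B^{-2}X^{2n-2d-1/4})$.
\end{proof}

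\section{Bounds for small moduli}

We treat the ordinary pairs by a local argument. The map $\G:\C^n\to\C^n$ is finite, so its restriction to any subvariety is generically an immersion. Writing $d\G$ for the Jacobian matrix, we deduce that
\begin{equation}\label{rank}
\dim\{\x\in\C^n:\ \operatorname{rank}d\G(\x)\le j\}\le j\qquad(0\le j\le n).
\end{equation}
Let $\boldsymbol J(\x)$ be the vector of minors of $d\G(\x)$ of order $n-1$. Consider the $\y\in\C^n$ for which some $\x\ne\boldsymbol0$ satisfies $\boldsymbol J(\x)=\boldsymbol0$ and $\G(\x)\wedge\G(\y)=\boldsymbol0$. By \eqref{rank}, they lie in a cone of codimension at least two, defined over $\Q$. Fix coprime non-constant integral forms $\Phi_1,\Phi_2$ vanishing on this cone. By the Nullstellensatz, there are $c,M\in\N$ such that
\begin{equation}\label{null}
c\,(x_i\Phi_j(\y))^M\in\bigl(\G(\x)\wedge\G(\y),\,\boldsymbol J(\x)\bigr)\subset\Z[\x,\y]\qquad(1\le i\le n,\ j=1,2).
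\end{equation}

For $K\ge1$, call $\y\in\mathcal X$ \emph{$K$-good} if it is regular and
\[
|\Phi_1(\y/X)|\ge1/K,\qquad\gcd(\Phi_1(\y),\Phi_2(\y))\le K.
\]
If the last condition fails and $K$ is large, then either both values are divisible by a large prime, or $\Phi_1(\y)$ is divisible by a high power of a small prime. The first event has small density by Lemma \ref{sieve}. So does the second, since the zero set of $\Phi_1$ in $\Z_p^n$ has measure zero. Hence
\begin{equation}\label{bad}
\#\{\y\in\mathcal X:\ \y\text{ is not $K$-good}\}\le(\delta(K)+o(1))X^n,
\end{equation}
where $\delta(K)\to0$ as $K\to\infty$.

\begin{lem}\label{small}
For $Z_0\ge1$, the sum of $\mathcal G(\x,\y)$ over the pairs for which $\y$ is $K$-good and $Z_0\le\mathcal G(\x,\y)\le X^{(n-4)/2}$ is $O_K(X^{2n}(Z_0^{-1}+X^{-1/4}))$.
\end{lem}

\begin{proof}
We use the following remark, both in a bounded region of $\R^n$ and in $\Z_p^n$. Suppose that every projection of a set $\mathcal T$ to $n-1$ coordinates has measure at most $\rho$. Then
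\begin{equation}\label{cov}
\mes\{\x:\ \G(\x)\in\mathcal T,\ |\boldsymbol J(\x)|_v\ge\eta\}\ll\rho/\eta.
\end{equation}
To see this, restrict to the set on which a given minor has size at least $\eta$, and fix the variable that the minor omits. By B\'ezout's theorem, the corresponding map in $n-1$ variables is at most $d^{n-1}$-to-one on this set. The change of variables formula then gives \eqref{cov}.

Fix a $K$-good $\y$, and let $1\le R\le X^{1/2}$. For primitive $\x\in\Z_p^n$, it follows from \eqref{null} that
\[
\max\{|\G(\x)\wedge\G(\y)|_p,\ |\boldsymbol J(\x)|_p\}\gg_K1,
\]
uniformly in $p$. The $\u\in\Z_p^n$ with $\u\wedge\G(\y)\equiv\boldsymbol0\bmod p^h$ lie in $O(p^h)$ classes modulo $p^h$. Thus, by \eqref{cov}, the primitive $\x\in\Z_p^n$ with $p^h\mid\G(\x)\wedge\G(\y)$ have measure $O_K(p^{-h(n-2)})$. (This is trivial when $p^h\ll_K1$.) By the Chinese remainder theorem, for each $q\le X$ there are $O_K(X^nq^{5/2-n})$ points $\x\in\mathcal X$ with $q\mid g(\x,\y)$.

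If $g(\x,\y)\ge R$, then $g(\x,\y)$ has either a divisor in $[R,X]$ or a prime factor exceeding $X^{1/2}$. By the preceding paragraph, the first alternative holds for $O_K(X^{2n}R^{7/2-n})$ pairs. The equations $\G(\x)\wedge\G(\y)=\boldsymbol0$ define a variety of codimension $n-1$ in $\C^{2n}$. By Lemma \ref{sieve}, the second alternative therefore holds for $O(X^{2n-(n-2)/2})$ pairs.

Suppose next that $|\G(\x)\wedge\G(\y)|_2\le X^{2d}/R$. On the cube of side $1/X$ centred at $\x/X$, one has $|\G(\t)\wedge\G(\y/X)|\ll1/R$. When $R$ is large in terms of $K$, it follows from \eqref{null} that $|\boldsymbol J(\t)|\gg_K1$ there. By \eqref{cov}, there are $O_K(X^nR^{2-n})$ such $\x$.

If $\mathcal G(\x,\y)\ge R^2$, then $g(\x,\y)\ge R$ or $|\G(\x)\wedge\G(\y)|_2\le X^{2d}/R$. We take $R=\min\{Z,X\}^{1/2}$, and find that for $Z\ge1$ the number of pairs with $\y$ $K$-good and $\mathcal G(\x,\y)\ge Z$ is
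\[
\ll_KX^{2n}\min\{Z,X\}^{-(2n-7)/4}.
\]
The lemma follows on multiplying by $Z$ and summing dyadically.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Put $X_1=A^{1/(2\ell+9)}$, so that $X_1\ge X$. By \eqref{hyp}, we have $X_1^{-2n-1}\le A^{-2}X^{-2d-1}$. Hence Lemma \ref{fourier} gives
\begin{equation}\label{decomp}
\widehat\mu(\bth)\ll A^{-2}X^{-2d-1}+\sum_{1\le q\le T\le X_1}T^{-2n-1}\,1_{\|q\bth\|\le T/A},
\end{equation}
where $q$ and $T$ run over integers. Put $B_T=c_0A/T$ with a small constant $c_0>0$, and note that $B_T\gg X^{2\ell+8}$. If $\bth=\alpha\F(\x)-\beta\F(\y)$ and $\|q\bth\|\le T/A$, then $(q\alpha,-q\beta)\in\mathcal E(\x,\y;B_T)$. The analogous statement holds for $\bth=\alpha\F(\x)$. Multiplication by $q$ preserves measure on $\R/\Z$, so Lemma \ref{single} yields
\begin{equation}\label{L1}
\sum_{\x\in\mathcal Y}\int_0^1|\widehat\mu(\alpha\F(\x))|\,d\alpha\ll A^{-1}X^{-d}(\#\mathcal Y+X^{n-1})\qquad(\mathcal Y\subset\mathcal X).
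\end{equation}
By orthogonality, the case $\mathcal Y=\mathcal X$ proves \eqref{first}.

Now suppose that $X^{n-d}/A\to\infty$. Fix $w$ and $K$, and write $W=w!$. For $m\in\Z$, put
\[
\Psi(m)=\frac{Ww}{AX^d}\,1_{W\mid m}\,\psi\Bigl(\frac{wm}{AX^d}\Bigr).
\]
The primitive vectors in a class $\u\bmod W$ with $\gcd(\u,W)=1$ are equidistributed, with density $W^{-n}\prod_{p>w}(1-p^{-n})$. Hence, uniformly for $|\a|\le A$,
\begin{equation}\label{model}
\sum_{\x\in\mathcal X}\Psi(f_{\a}(\x))=A^{-1}X^{n-d}\bigl(\mathfrak S_{\a}(w)\mathfrak J_{\a}(w)+o(1)\bigr).
\end{equation}
By Poisson summation, $1_{m=0}-\Psi(m)=\int_0^1\chi(\alpha)e(\alpha m)\,d\alpha$, where
\[
\chi(\alpha)=1-\sum_{b\in\Z}\max\Bigl\{0,\ 1-\frac{AX^d}w\Bigl|\alpha-\frac bW\Bigr|\Bigr\}.
\]
For large $A$ we have $0\le\chi\le1$. Write
\[
\mathcal I_{\a}(X)-\sum_{\x\in\mathcal X}\Psi(f_{\a}(\x))=D_{\a}+D'_{\a},
\]
where $D_{\a}$ is the contribution of the $K$-good points and $D'_{\a}$ is that of the others. Both $1_{m=0}$ and $\Psi(m)$ are non-negative, and have Fourier transforms bounded by $1$. It follows from \eqref{L1} and \eqref{bad} that
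\begin{equation}\label{Dbad}
\sum_{\a}\mu(\a)|D'_{\a}|\ll(\delta(K)+o(1))A^{-1}X^{n-d},
\end{equation}
with an implied constant independent of $w$ and $K$.

We estimate $D_{\a}$ in mean square. On opening the square and using \eqref{decomp}, we obtain
\begin{equation}\label{L2}
\sum_{\a}\mu(\a)|D_{\a}|^2\ll A^{-2}X^{2n-2d-1}+\sum_{1\le q\le T\le X_1}T^{-2n-1}\,\Sigma(q,T),
\end{equation}
where
\[
\Sigma(q,T)=\sum_{\x,\y\ K\text{-good}}\ \iint_{(q\alpha,-q\beta)\in\mathcal E(\x,\y;B_T)}\chi(\alpha)\,d\alpha\,d\beta .
\]
Put $Z_0=w^{1/2}$. By \eqref{ordinary} and Lemmas \ref{large} and \ref{small}, the pairs which are non-ordinary or have modulus at least $Z_0$ contribute
\[
\ll_KT^2A^{-2}X^{2n-2d}\bigl(Z_0^{-1}+X^{-1/4}+AX^{d-n}\bigr).
\]
For the remaining pairs, \eqref{ordinary} and Lemma \ref{small} (with $1$ in place of $Z_0$) show that the sets $\mathcal E(\x,\y;B_T)$ have total measure $O_K(T^2A^{-2}X^{2n-2d})$. We claim that for these pairs
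\begin{equation}\label{chi}
\chi(\alpha)\ll Z_0T/w
\end{equation}
throughout the range of integration.

For such a pair, we have $g=g(\x,\y)\ll Z_0$ and $|\G(\x)\wedge\G(\y)|_2\ge X^{2d}/Z_0$. Since $\omega=\Pi$, the vector $q\alpha\G(\x)-q\beta\G(\y)$ lies within $1/B_T$ of a point of $\Pi\cap\Z^n$. The lattice spanned by $\G(\x)$ and $\G(\y)$ has index $g$ in $\Pi\cap\Z^n$, so this point is $(b_1\G(\x)+b_2\G(\y))/g$ with $b_1,b_2\in\Z$. On taking the exterior product with $\G(\y)$, we find that
\[
\Bigl|\alpha-\frac{b_1}{qg}\Bigr|\ll\frac{Z_0T}{AX^d}.
\]
If $qg\le w$, then $qg\mid W$, and \eqref{chi} follows from the definition of $\chi$. If $qg>w$, then $Z_0T\gg w$ and \eqref{chi} is trivial.

We insert these bounds into \eqref{L2}, and conclude that
\[
\sum_{\a}\mu(\a)|D_{\a}|^2\ll_K\bigl(w^{-1/2}+o(1)\bigr)A^{-2}X^{2n-2d}.
\]
The measure $\mu$ has bounded total mass, and $\mu(\a)\ge A^{k-N}$ on $\mathfrak A(A;P)$. By the Cauchy--Schwarz inequality, \eqref{model} and \eqref{Dbad}, the upper limit in Theorem \ref{T1} is therefore $O(\delta(K))+O_K(w^{-1/4})$. Letting $w\to\infty$ and then $K\to\infty$ completes the proof. \qed

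\section{Proof of Theorem \ref{T2}}

We begin with the large primes. Put
\[
\sigma^*(\a;p)=p^{1-n}\#\{\x\in\mathbb F_p^n:\ f_{\a}(\x)=0,\ \nabla f_{\a}(\x)\ne\boldsymbol0\}.
\]
By Hensel's lemma, $\sigma(\a;p^h)\ge\sigma^*(\a;p)$ for all $h\ge1$. Let $p$ be large, and let $\a$ be uniformly distributed in $\mathbb F_p^N$. For $[\x]\in\P^{n-1}(\mathbb F_p)$, the event $f_{\a}(\x)=0$ has probability $1/p$. It is independent of the corresponding event for $[\y]$ unless $\F(\x)$ and $\F(\y)$ are proportional, and this happens for $O(1)$ points $[\y]$. Hence $\sigma(\a;p)$ has mean $1-p^{-n}$ and variance $O(p^{2-n})$. By \eqref{rank}, the expected number of $\x\in\mathbb F_p^n$ with $\nabla f_{\a}(\x)=\boldsymbol0$ is $\sum_{\x}p^{-\operatorname{rank}d\F(\x)}=O(1)$. Thus
\begin{equation}\label{modp}
p^{-N}\sum_{\a\in\mathbb F_p^N}|\sigma^*(\a;p)-1|\ll p^{1-n/2}\le p^{-3}.
\end{equation}

The properties of $\mu_p$ recorded before Lemma \ref{fourier} now give $\int|\sigma^*(\a;p)-1|\,d\mu_p\ll p^{-2}$. By weak convergence, for large $w_0$ and any fixed $w$,
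\[
\limsup_{A\to\infty}\sum_{\a}\mu(\a)\sum_{w_0<p\le w}|\sigma^*(\a;p)-1|\ll1/w_0.
\]
We choose $w_0$ large in terms of $\eps$. Then the inner sum is at most $1/2$ for all but $(\eps/2+o(1))A^{N-k}$ vectors $\a\in\mathfrak A(A;P)$. For these vectors,
\begin{equation}\label{tail}
\prod_{w_0<p\le w}\sigma^*(\a;p)\ge1/2.
\end{equation}

To treat the remaining places, we check that $\Disc f_{\a}$ does not vanish identically on $\{P=0\}$. When $P$ is the zero polynomial, this is Bertini's theorem. Otherwise, suppose that it did vanish. On some open subset of the complex hypersurface $P=0$, we could then choose a singular point $\x(\a)\neq\boldsymbol 0$ of $f_{\a}$ holomorphically. Differentiating the identity $\langle\a,\F(\x(\a))\rangle=0$ shows that $\nabla P(\a)$ is proportional to $\F(\x(\a))$. Since $P$ is non-singular, its projective Gauss map is finite, and so $N-2\le n-1$. This contradicts admissibility.

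Hence the set $\{\Disc f_{\b}=0\}$ is null for every $\mu_v$. We may therefore choose $\delta>0$ so that all but $(\eps/2+o(1))A^{N-k}$ vectors $\a\in\mathfrak A(A;P)$ satisfy
\begin{equation}\label{disc}
|\Disc f_{\a/A}|\ge\delta\qquad\text{and}\qquad|\Disc f_{\a}|_p\ge\delta\quad(p\le w_0).
\end{equation}
At each of these finitely many places $v$, consider the $\b$ with $|\b|_v\le1$ and $|\Disc f_{\b}|_v\ge\delta$ for which $f_{\b}$ has a non-trivial zero. They form a compact set, and all of these zeros are non-singular. By Hensel's lemma and the implicit function theorem, there is thus a constant $c\in(0,1)$ with the following property. Whenever \eqref{disc} holds and $f_{\a}$ has non-trivial zeros at these places, one has
\[
\mathfrak J_{\a}(w)\ge c\quad(w\ge1)\qquad\text{and}\qquad\sigma(\a;p^h)\ge c\quad(p\le w_0,\ h\ge0).
\]
Since $\sigma(\a;q)$ is multiplicative in $q$, these bounds and \eqref{tail} give $\mathfrak S_{\a}(w)\mathfrak J_{\a}(w)>c^{w_0+1}/4$. This lower bound is independent of $w$, and we take it for $\kappa$. \qed

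\begin{thebibliography}{99}
\bibitem{Bh} M. Bhargava, \emph{The geometric sieve and the density of squarefree values of invariant polynomials}, arXiv:1402.0031.
\bibitem{Bi} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. Ser. A \textbf{265} (1962), 245--263.
\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.
\bibitem{BLS} T. Browning, P. Le Boudec and W. Sawin, \emph{The Hasse principle for random Fano hypersurfaces}, Ann. of Math. \textbf{197} (2023), 1115--1203.
\bibitem{BZ} T. Browning and A. Zanoli, \emph{$99.99\%$ of cubic surfaces have a rational point}, arXiv:2611.33932.
\bibitem{BD} J. Br\"udern and R. Dietmann, \emph{Random Diophantine equations, I}, Adv. Math. \textbf{256} (2014), 18--45.
\bibitem{Ca} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.
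\bibitem{DW} Y. Diao and L. Wurzinger, \emph{Improved bounds in Birch's theorem for forms in many variables}, arXiv:2609.00757.
\bibitem{vS} L. van den Dries and K. Schmidt, \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. \textbf{76} (1984), 77--91.
\bibitem{Du} T. W. Dub\'e, \emph{The structure of polynomial ideals and Gr\"obner bases}, SIAM J. Comput. \textbf{19} (1990), 750--773.
\bibitem{FY} D. Flores Galiote and K. Yeon, \emph{The Hasse principle for random homogeneous polynomials in thin sets}, arXiv:2506.01291.
\bibitem{HB} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. \textbf{155} (2002), 553--595.
\bibitem{LLY} H. Lee, S. Lee and K. Yeon, \emph{The local solubility for homogeneous polynomials with random coefficients over thin sets}, arXiv:2308.13685.
\bibitem{MR} D. McKinnon and M. Roth, \emph{Seshadri constants, Diophantine approximation, and Roth's theorem for arbitrary varieties}, Invent. Math. \textbf{200} (2015), 513--583.
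\bibitem{PV} B. Poonen and J. F. Voloch, \emph{Random Diophantine equations}, in: Arithmetic of higher-dimensional algebraic varieties, Progr. Math. \textbf{226}, Birkh\"auser, 2004, 175--184.
\bibitem{Sa} P. Salberger, \emph{Counting rational points on projective varieties}, Proc. Lond. Math. Soc. \textbf{126} (2023), 1092--1133.
\bibitem{Sk} C. M. Skinner, \emph{Forms over number fields and weak approximation}, Compositio Math. \textbf{106} (1997), 11--29.
\bibitem{Ye} K. Yeon, \emph{The Hasse principle for homogeneous polynomials with random coefficients over thin sets}, arXiv:2305.08035.
\bibitem{Za} A. Zanoli, \emph{Average density of rational points on quartic surfaces}, arXiv:2611.32640.
\end{thebibliography}
\end{document}
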